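\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}\newcommand{\eps}{\varepsilon}\newcommand{\hr}{\hat\rho}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\title{Crystalline Order in Quantum Coulomb Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider classical point nuclei which may occupy the sites of a cubic lattice, together with neutralizing electrons. The electrons move in three-dimensional space and are described by the many-body Schr\"odinger operator. All forces are Coulomb forces.

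For a large nuclear charge $z$ and a lattice spacing equal to any fixed multiple of $z^{-1/3}$, we prove that the nuclei crystallize in an interval of chemical potentials. At zero temperature the only minimizing configurations are two face-centred cubic lattices, uniformly in the volume. At low positive temperature there is long-range order and the translation symmetry is broken. A binary alloy likewise orders in the rock-salt pattern.

No spectral gap, reflection positivity or expansion is used. The main tool is a way to cut, displace and screen a correlated many-electron state at a small cost per unit area.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}
Matter made of electrons and nuclei is stable \cite{DL,LT} and has a free energy per unit volume \cite{LL}. Hainzl, Lewin and Solovej \cite{HLS} found a general method for proving the second statement. Two of their examples have classical nuclei. In one of them, treated earlier by Fefferman \cite{F}, the nuclei are clamped on a periodic set. In the other they choose their positions. It is expected that the second system turns by itself into the first. Proving this for some neutral system is Problem 13 in Simon's list \cite{S}, see also the review \cite{BL}. The existence of the thermodynamic limit gives no information on this question.

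We answer it when the positions available to the nuclei are the sites of a cubic lattice. No approximation is made on the electrons. We show that heavy nuclei select one of the two face-centred cubic sublattices, exactly at zero temperature and with long-range order at positive temperature (Theorem \ref{main}). To our knowledge this is the first proof of a symmetry-breaking phase transition in a three-dimensional system of continuum quantum electrons with the full Coulomb interaction. The restriction to lattice sites is essential in our proof. Simon's problem for unrestricted nuclei remains open.

\medskip

The closest earlier result is due to Kennedy and Lieb \cite{KL}, see also Brandt and Schmidt \cite{BS}. They proved crystalline order for classical nuclei on a lattice, with electrons which hop on the same lattice, do not interact with each other, and feel the nuclei through an on-site potential. For classical lattice charges, long-range order was obtained from reflection positivity by Fr\"ohlich, Israel, Lieb and Simon \cite{FILS}. The corresponding ground state problem is also studied in \cite{BK}. For quantum Coulomb systems in the continuum, crystallization is known in one dimension \cite{BrL,JJ,BLB}. The theorems for freely moving particles in higher dimensions, such as \cite{FT} and the recent solution of the planar Wigner problem \cite{MS}, concern classical energies.

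These methods do not apply to our model. It has no particle-hole symmetry. The electrons may well form a metal, so that quantum Pirogov-Sinai theory \cite{DFF} is not available either. An asymptotic formula for the energy does not suffice, however precise it is. Its error is proportional to the volume, whereas the order can be destroyed by domain walls which are arbitrarily far apart. We must therefore show that the many-body corrections cancel in the bulk, without computing them.

\medskip

The proof has three parts. First, a reflection argument in the periodic Thomas-Fermi theory of Lieb and Simon \cite{LS} gives an exact decomposition of the Hamiltonian. It is the sum of a nearest-neighbour Ising antiferromagnet and of terms which are almost non-negative.

Next, we remove a domain wall by translating one side of it, as Dobrushin did for the Ising antiferromagnet \cite{Do}. The electrons are translated together with the nuclei, so that they keep their unknown correlation energy. We cut their state with the Fock space localization of \cite{HLS}, and we fill the hole with new electrons which absorb the electric flux. Screening constructions of this kind are known for classical systems \cite{ACO,SS,AS}.

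Finally, the flux is here a quantum observable. It fluctuates, and in a large system it will somewhere be too strong to be screened. We therefore measure it, one cell after the other, and enlarge the hole wherever it is found to be strong. The field energy removed in this way pays for the enlargement. Noisy observations of the electrons were also used, for another purpose, in the recent proof of the ionization conjecture \cite{OAI}. We need no result of that work.

\medskip

Section 1 collects some facts on the periodic Coulomb potential and two semiclassical estimates. In Section 2 we state our results and derive them from three propositions, which are proved in Section 3. The Appendix contains what we need on measuring and cutting a many-electron state.

\section{Preliminaries}
\subsubsection*{Notation}
Let $L\geq100$ be an even integer, $\T=\R^3/L\Z^3$ and $\Lambda=\Z^3/L\Z^3$. The cell of the site $k\in\Lambda$ is $Q_k=k+[-\frac12,\frac12]^3$. We fix $\lambda>0$ and use three small parameters $h$, $\vartheta$ and $r$, where $1/r\geq100$ is an even integer. For electrons at $X=(x_1,\dots,x_N)$ we write
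$$\hr=h^3\sum_i\delta_{x_i},\qquad \cK=\lambda^{-1}h^5\sum_i(-\Delta_{x_i}).$$
A \emph{state} $\Gamma$ is a density matrix on $\bigwedge^NL^2(\T,\mathbb C^2)$ with finite kinetic energy. Its entropy is $S(\Gamma)$ and its expectations are written $\av{\cdot}$. The words ``almost surely'' refer to the law of $X$ in the state. The constants $c,C>0$ depend only on $\lambda$ and on the number $\zeta$ of Section 2, unless otherwise stated. The constants $C_r$ also depend on $r$.

\subsection{The periodic Coulomb potential}
Let $G=G_L$ be the solution of $-\Delta G=4\pi(\delta-L^{-3})$ on $\T$ with mean zero, and let $c_L=\lim_{x\to0}(G(x)-|x|^{-1})$. By scaling,
$$-C/L\leq G\leq C|x|^{-1},\qquad |c_L|\leq C/L,\qquad |\nabla^2G|\leq C|x|^{-3}.$$
The quadratic form $D(f)=\frac12\int (G*f)\,df$ is non-negative. When $\int f=0$, Thomson's principle states that
\begin{equation}\label{thomson}
D(f)=2\pi\min\Big\{\int_\T|F|^2\ :\ \dv F=f\Big\},
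\end{equation}
with minimizer $F=-\nabla G*f/4\pi$.

Fix a radial probability density $g_1$ with support in the unit ball and with $\sqrt{g_1}$ smooth. Let $g=r^{-3}g_1(\cdot/r)$ and $Y=|x|^{-1}-g*g*|x|^{-1}$. By Newton's theorem, $0\leq Y\leq|x|^{-1}\1(|x|\leq2r)$. For a real measure $\rho$ with bounded potential and $\int\rho=h^3N$, define
\begin{align*}
\cC(X,\rho)&=h^6\sum_{i<j}G(x_i-x_j)+\frac{c_L}2h^6N-\int G*\rho\,d\hr+D(\rho),\\
\cY(X,\rho)&=h^6\sum_{i<j}Y(x_i-x_j)-\kappa_rh^6N-\int Y*\rho\,d\hr+\frac12\int Y*\rho\,d\rho,
\end{align*}
where $\kappa_r=\frac12(g*g*|x|^{-1})(0)$. Then
\begin{equation}\label{smear}
\cC(X,\rho)=D\big(g*(\hr-\rho)\big)+\cY(X,\rho).
\end{equation}
Indeed $G-g*g*G=Y-L^{-3}\int Y$, since both sides have the same Laplacian and mean zero. It suffices to expand $D$. The terms containing $L^{-3}\int Y$ cancel by neutrality.

\subsection{Two semiclassical estimates}
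The pressure of the free electron gas is $P(u)=2\lambda^{3/2}u_+^{5/2}/(15\pi^2)$. Its Legendre transform $P^*(\rho)$ is a multiple of $\rho^{5/3}$.

\begin{lemma}[Lower bound]\label{lower}
Let $\Omega\subset\T$ be a union of cubes of the grid $r\Z^3$. Assume that, on each of them, $V$ is a translate of a member of a fixed finite family of $L^{5/2}$ functions. Every state whose electrons are in $\Omega$ satisfies
$$\av{\cK-\int V\,d\hr}-h^3\vartheta\, S(\Gamma)\geq-(1-r)^{-3/2}\int_\Omega P(V)-o(1)|\Omega|,$$
where $o(1)\to0$ as $h,\vartheta\to0$ with $r$ fixed, uniformly in $\Omega$, $L$ and $N$.
\end{lemma}
\begin{proof}
Impose Neumann conditions on the cubes. By the Pauli principle, each cube contributes to $(1-r)\cK-\int V d\hr$ at least
$$-h^3\tr\big(-(1-r)\lambda^{-1}h^2\Delta-V\big)_-.$$
By Weyl's law for Neumann cubes \cite{LS,FLW}, this converges to $-(1-r)^{-3/2}\int P(V)$, and only finitely many operators occur. The remainder $r\av{\cK}-h^3\vartheta S$ is at least the free energy of the ideal Fermi gas. Since $\log(1+x)\leq x$, it is bounded below by
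$$-h^3\vartheta\tr e^{rh^2\Delta/(\lambda\vartheta)}\geq-C_r(h^3\vartheta+\vartheta^{5/2})|\Omega|.\qedhere$$
\end{proof}

\begin{lemma}[Trial state]\label{trial}
Let $0\leq\tilde\rho\in L^{5/3}(\T)$ be such that $N=h^{-3}\int\tilde\rho$ is an integer. There is an $N$-electron state with $\av{\hr}=g*\tilde\rho$ and
$$\av{\cK}\leq\int P^*(\tilde\rho)+C_rh^2\int\tilde\rho,$$
$$\av{h^6\sum_{i<j}G(x_i-x_j)+\frac{c_L}2h^6N}\leq D(g*\tilde\rho)+Ch^3\int\tilde\rho.$$
\end{lemma}
\begin{proof}
Let $f_{y,p}(x)=e^{ip\cdot(x-y)/h}\sqrt g(x-y)$ and, for each spin,
$$\gamma=(2\pi h)^{-3}\iint\1\big(p^2\leq\lambda (P^*)'(\tilde\rho(y))\big)\,|f_{y,p}\rangle\langle f_{y,p}|\,dy\,dp.$$
Then $0\leq\gamma\leq1$, and $\gamma$ has the required density and kinetic energy. Lieb's variational principle \cite{L81} says that such a $\gamma$, with integer trace $N$, is the one-body density matrix of an $N$-particle state in which any non-negative pair interaction is at most its Hartree-Fock value. Apply this to $G+C/L\geq0$ and drop the exchange term.
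\end{proof}

\section{Crystallization of a lattice gas and of a binary alloy}
\subsection{The model and the main results}
Fix a rational number $\zeta\in[0,1)$, and let $z$ and $\zeta z$ be integers. A configuration of nuclei is an $\eta\in\{0,1\}^\Lambda$. It places a point charge $zm_k$ at the position $ak$ of the torus $a\T$, where
$$m_k=1\ \text{ if }\eta_k=1,\qquad m_k=\zeta\ \text{ if }\eta_k=0.$$
For $\zeta=0$ this is a lattice gas of identical nuclei, in which a site may be empty. For $\zeta>0$ it is a binary alloy. We add $N=z\sum_km_k$ electrons, so that the system is neutral. Denoting by $y_\alpha$ and $e_\alpha$ the positions and charges of all the particles, the Hamiltonian is
$$H_\eta=\sum_{i=1}^N(-\Delta_{x_i})+\sum_{\alpha<\beta}e_\alpha e_\beta\,G_{aL}(y_\alpha-y_\beta)+\frac{c_{aL}}2\sum_\alpha e_\alpha^2$$
on $\bigwedge^NL^2(a\T,\mathbb C^2)$. The last term is the usual interaction of each particle with its own periodic images. With $|\eta|=\sum_k\eta_k$, the free energy of $\eta$ and the Gibbs distribution of the nuclei are
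$$\boxed{\ \cF(\eta)=-T\log\tr e^{-H_\eta/T}-\mu|\eta|,\qquad \mathbb P(\eta)=Z^{-1}e^{-\cF(\eta)/T}.\ }$$
At $T=0$ we set $\cF(\eta)=\inf\operatorname{spec}(H_\eta)-\mu|\eta|$. The model is invariant under all the translations of $\Lambda$.

The local order parameter is $\sigma_k=(-1)^{k_1+k_2+k_3}(2\eta_k-1)$. In the two configurations $\eta^\pm$ with $\sigma\equiv\pm1$, the nuclei of charge $z$ form a face-centred cubic lattice. A \emph{wall} is a nearest-neighbour edge $kl$ with $\sigma_k\neq\sigma_l$, that is, with $\eta_k=\eta_l$. This common value is its \emph{type}. The number of walls is $w(\eta)=w_0(\eta)+w_1(\eta)$.

\begin{thm}[Crystallization]\label{main}
For every $\lambda>0$ and every $\zeta$, there are a non-empty open interval $\mathcal I$ and constants $z_*,T_*,c,C>0$ with the following property. Assume that
$$z\geq z_*,\qquad a=\lambda z^{-1/3},\qquad z^{-7/3}\mu\in\mathcal I,\qquad 0\leq T\leq T_*z^{4/3},$$
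and let $L\geq100$ be any even integer.

\smallskip
\noindent$\bullet$ \emph{(Periodic ground states).} For all $\eta$,
\begin{equation}\label{gs}
\cF(\eta)\geq\cF(\eta^\pm)+c\,z^{7/3}w(\eta).
\end{equation}
In particular $\eta^+$ and $\eta^-$ are the only minimizers.

\smallskip
\noindent$\bullet$ \emph{(Long-range order).} If $T>0$, then for all $k,l\in\Lambda$
\begin{equation}\label{lro}
\mathbb P(\sigma_k\neq\sigma_l)\leq p:=C\exp\big(-c\,z^{7/3}/T\big)\leq\tfrac14 .
\end{equation}
\end{thm}

\begin{remark}
The charge $z$ is fixed and the volume is arbitrary. The length $z^{-1/3}$ is the size of the bulk of an atom, and $\lambda$ need not be small or large. The scale $z^{4/3}$ is that of the Fermi temperature. We have not estimated $z_*$.
\end{remark}

\begin{remark}
Nothing is assumed or proved about the phase of the electrons. The proof is the same for any fixed number of spin states, in particular for the spinless electrons of \cite{HLS}. We use periodic boundary conditions, rather than the Dirichlet conditions of \cite{HLS}, so that the symmetry is exact in finite volume.
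\end{remark}

\begin{cor}[Phase transition]\label{transition}
Let $T>0$ in Theorem \ref{main}, and let $f_L(b)$ be the free energy per site when $-b\sum_k\sigma_k$ is added to $\cF(\eta)$. Then
$$\limsup_{L\to\infty}\big(f_L(b)-f_L(0)\big)\leq-|b|\sqrt{1-2p}.$$
Hence no limit of $f_L$ is differentiable at $b=0$. Moreover, every limit of $\mathbb P$ as $L\to\infty$ contains two mutually singular components, which are invariant under the face-centred cubic translations and are exchanged by a unit translation.
\end{cor}
\begin{proof}
The variable $M=L^{-3}\sum_k\sigma_k\in[-1,1]$ is symmetric, and $\mathbb E M^2\geq1-2p$. Thus $\mathbb P(\pm M\geq m)\geq(1-2p-m^2)/2$, which gives $f_L(b)-f_L(0)\leq-m|b|+O(L^{-3})$ for all $0<m<\sqrt{1-2p}$. In a limit measure, the spatial average $M$ exists by the ergodic theorem, satisfies $\mathbb EM^2\geq1-2p$, and changes sign under a unit translation. The two components are obtained by conditioning on $\pm M>0$.
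\end{proof}

\subsection{Proof of Theorem \ref{main}}
We give the main steps here. The three propositions are proved in Section 3.

\subsubsection*{Step 1. Change of units.}
We measure lengths in units of $a$, and all energies, including $\mu$ and $T$, in units of $z^2/a=z^{7/3}/\lambda$. Put $h=z^{-1/3}$. The kinetic energy becomes $\cK$, an electron has charge $-h^3$ and the nuclei have charges $m_k$. The temperature is $T=h^3\vartheta$ with $\vartheta\leq\lambda T_*$. We have to prove the theorem for $h$ and $\vartheta$ small enough. The free energy $\cF(\eta)$ is the minimum over states of
$$\cF_\eta[\Gamma]=\av{H_\eta}-\mu|\eta|-TS(\Gamma).$$

\subsubsection*{Step 2. An Ising model inside the Hamiltonian.}
\begin{prop}[Decomposition of the Hamiltonian]\label{ising}
There are constants $J,\rho_0>0$, an open interval of values of $\mu$, and, for every $\eta$, a function $\phi_\eta$ and a real measure $\rho_\eta$ of mass $\sum_km_k$, such that
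\begin{equation}\label{decomp}
H_\eta-\mu|\eta|=\cD(\eta)+\int P(\phi_\eta)+\cK-\int\phi_\eta\,d\hr+\cC(X,\rho_\eta),
\end{equation}
$$\cD(\eta)=\mathrm{const}+J_0w_0(\eta)+J_1w_1(\eta),\qquad J_0,J_1\geq J.$$
On $Q_k$, both $\phi_\eta$ and $\rho_\eta$ depend only on $\eta$ at $k$ and its six neighbours, in a translation covariant way. They are independent of $h$ and $L$, and satisfy there
$$|\phi_\eta|\leq C|x-k|^{-1},\qquad|\rho_\eta|\leq C|x-k|^{-3/2}dx+C\,dS_{\partial Q_k}.$$
If $k$ is not the end of a wall, then $\rho_\eta=P'(\phi_\eta)\geq\rho_0$ on $Q_k$.
\end{prop}

By \eqref{thomson} and \eqref{smear} we have
\begin{equation}\label{field}
\cC(X,\rho_\eta)=2\pi\int|E|^2+\cY(X,\rho_\eta),\qquad E:=-\frac1{4\pi}\nabla G*g*(\hr-\rho_\eta).
\end{equation}
The field $E$ is a smooth function of $X$, and
\begin{equation}\label{gauss}
\dv E=g*(\hr-\rho_\eta),\qquad|\nabla_{x_i}E(x)|\leq C_rh^3(1+|x-x_i|)^{-3}.
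\end{equation}

\subsubsection*{Step 3. Finding a region surrounded by a weak field.}
We use two more parameters $E_*\in(0,1]$ and $\ell\geq100$. From now on, $\eps$ denotes any quantity which may depend on them, is independent of $L$ and of the configuration, and satisfies
$$\lim_{r\to0}\ \limsup_{h,\vartheta\to0}\ \eps=0.$$
Distances to sets are taken in the norm $|\cdot|_\infty$. For $B\subset\Lambda$, let $d(x)$ be the distance from $x\in\T$ to $\bigcup_{k\in B}Q_k$, and let $w_B$ be the number of walls with both ends in $B$. The \emph{clusters} of $B$ are its connected components when sites at distance at most $3\ell$ are declared adjacent.

\begin{prop}[Exploration]\label{explore}
Let $W$ be a non-empty set of walls of $\eta$. There are a set $B\subset\Lambda$ and a state $\Gamma_*$ with the following properties.
\begin{description}
\item[(B1)] $B$ contains the ends of the walls of $W$, and each cluster of $B$ contains one of them. Every wall with an end in $\{d\leq2\ell\}$ has both ends in $B$.
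\item[(B2)] For every site $k$ with $0<d(k)\leq\ell$, almost surely in $\Gamma_*$,
$$\|E\|_{L^2(Q_k)}\leq2E_*,\qquad\int(1+|x-k|)^{-6}d\hr(x)\leq C.$$
\item[(B3)] Almost surely in $\Gamma_*$, $\ w_B+\int_{\{d=0\}}|E|^2\geq cE_*^2|B|$.
\item[(B4)] $\cF_\eta[\Gamma_*]\leq\cF(\eta)+\eps|B|$.
\end{description}
\end{prop}

\subsubsection*{Step 4. Removing walls.}
Call two walls adjacent if they lie on a common plaquette, and call the connected components of the set of walls \emph{contours}. A plaquette contains an even number of walls, all in the same contour. Each contour is therefore a cocycle modulo 2 on $\Lambda$. We say that it is \emph{winding} if it meets some straight closed lattice line in an odd number of edges. It then meets all the $L^2$ lines parallel to this one. A contour which is not winding is a \emph{cut}, by which we mean the set of edges across which some function $\Lambda\to\{\pm1\}$ changes sign. The set of all walls is the cut of $\sigma$. It follows that any union of contours which includes all the winding ones is a cut.

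\begin{prop}[Peierls estimate]\label{surgery}
There are $E_*$, $\ell$, $r$ and $c>0$, depending only on $\lambda$ and $\zeta$, such that the following holds when $h$ and $\vartheta$ are small enough. Let $W$ be a non-empty union of contours of $\eta$ which includes all the winding ones, and let $B$ be given by Proposition \ref{explore}. There is a configuration $\eta'$ with $w(\eta')=w(\eta)-w_B$ and
\begin{equation}\label{peierls}
\cF(\eta')\leq\cF(\eta)-c|B|.
\end{equation}
Moreover $\eta$ is determined by $\eta'$, $B$ and the restriction of $\eta$ to $\{d\leq5\}$.
\end{prop}

\subsubsection*{Step 5. Conclusion.}
Take for $W$ the set of all walls. Then $\eta'$ is $\eta^+$ or $\eta^-$, which have the same free energy, and $|B|\geq w(\eta)/3$. This proves \eqref{gs}.

Assume now that $\sigma_k\neq\sigma_l$. If there are winding contours, let $W$ be their union. Each cluster of $B$ then has at least $L^2$ sites.

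If there are none, $\pm\sigma$ is the product of the sign functions of the contours. One of these takes different values at $k$ and $l$, and we let $W$ be the corresponding contour. Then $B$ has a single cluster, which comes within a distance $C|B|$ of $\{k,l\}$. Indeed $|W|\leq3|B|$, and the claim is obvious if $|W|>L/2$. Otherwise $W$ lies in a cube of side $|W|+1$ with connected complement, and this cube must contain $k$ or $l$.

In both cases the number of possible sets $B$ with $n$ sites is at most $C^n$. In the first case this uses that there are at most $n/L^2$ clusters, and that $(L^3)^{n/L^2}\leq C^n$. For given $B$, the map $\eta\mapsto\eta'$ is at most $2^{11^3n}$-to-one. By \eqref{peierls},
$$\mathbb P(\sigma_k\neq\sigma_l)\leq\sum_{n\geq1}C^ne^{-cn/T}.$$
Since $T=h^3\vartheta$ is small, this is \eqref{lro} in the new units.\qed

\section{Proofs}
\subsection{The Thomas-Fermi crystal: proof of Proposition \ref{ising}}
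\paragraph*{Step 1. An identity.}
Let $m=\sum_km_k\delta_k$ and $\phi=G*(m-\rho)+c_0$, where $\rho$ has a continuous potential and $\int\rho=\int m$. Thus $\rho=m+\Delta\phi/4\pi$. Let $V_{\rm n}=\sum_{k<l}m_km_lG(k-l)+\frac{c_L}2\sum_km_k^2$ be the energy of the nuclei. The Coulomb part of $H_\eta$ equals
$$\cC(X,\rho)-\int\phi\,d\hr+\mathcal J(\phi),\qquad\mathcal J(\phi):=c_0\int m+V_{\rm n}-D(\rho).$$
With $\phi^{\rm reg}(k)=\lim_{x\to k}(\phi(x)-m_k|x-k|^{-1})$, substitution gives the local formula
\begin{equation}\label{local}
\mathcal J(\phi)=\frac12\sum_km_k\phi^{\rm reg}(k)+\frac12\int\phi\,d\rho.
\end{equation}
Hence \eqref{decomp} holds for any choice of $\phi_\eta$, with
$$\cD(\eta)=\mathcal J(\phi_\eta)-\int P(\phi_\eta)-\mu|\eta|.$$

\paragraph*{Step 2. The two cell potentials.}
Let $m^+$ be the nuclear charge of $\eta^+$. On the torus of side 2, the strictly convex functional $\int P^*(\rho)-\int\rho\,G_2*m^++D(\rho)$ has a unique minimizer among the $\rho\geq0$ with $\int\rho=\int m^+$ \cite[Section VI]{LS}. It is $\rho=P'(\phi^+)$, where
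$$-\Delta\phi^+=4\pi\big(m^+-P'(\phi^+)\big).$$
By uniqueness, $\phi^+$ has all the symmetries of $\eta^+$. It is harmonic where it is negative, so that $\phi^+\geq0$. The strong maximum principle gives $\min\phi^+>0$, and $\phi^+$ is smooth away from the nuclei. We set $\rho_0=P'(\min\phi^+)$.

Let $u_1$ and $u_0$ be the restrictions of $\phi^+$ to an even and to an odd cell, both translated to $Q=Q_0$. They are invariant under the symmetries of the cube. Since $\phi^+$ is $C^1$ across the faces, we find
\begin{equation}\label{match}
u_1=u_0\quad\text{and}\quad\partial_nu_1=-\partial_nu_0\quad\text{on }\partial Q,
\end{equation}
where $n$ is the outer normal. The difference $v=u_1-u_0$ vanishes on $\partial Q$ and tends to $+\infty$ at the origin. Elsewhere it solves $\Delta v=Vv$ with $V\geq0$ locally bounded, because $P'$ is increasing. Thus $v>0$ inside $Q$. By Hopf's lemma, $\partial_nu_0=-\partial_nu_1>0$ at the centre of each face.

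\paragraph*{Step 3. Arbitrary configurations.}
Let $\phi^0=u_{\eta_k}(\cdot-k)$ on $Q_k$. By \eqref{match} this function is continuous for every $\eta$. The associated measure is
$$\rho^0=\sum_k\Big(P'(u_{\eta_k})\1_{Q_k}dx-\frac1{4\pi}\partial_nu_{\eta_k}\,dS_{\partial Q_k}\Big).$$
By \eqref{local}, $\mathcal J(\phi^0)-\int P(\phi^0)=\sum_kd_{\eta_k}$ for two constants $d_0$ and $d_1$.

The surface charges in $\rho^0$ cancel on every face, except on those crossed by a wall. A wall of type $i$ carries the charge $\nu_i=-(2\pi)^{-1}\partial_nu_i\,dS$, whose density does not vanish at the centre of the face. Let $b$ be a smooth radial function supported within a distance $1/4$ of this centre. By \eqref{local}, adding $b$ to $\phi^0$ increases $\mathcal J-\int P$ by
$$\int b\,d\nu_i-\frac1{8\pi}\int|\nabla b|^2-\int\big(P(\phi^0+b)-P(\phi^0)-P'(\phi^0)b\big).$$
This is a number $\gamma_i>0$ if $b=b_i$ is a small multiple of a suitable bump function. We define $\phi_\eta$ by adding $b_i$ to $\phi^0$ at each wall of type $i$, and we let $\rho_\eta=m+\Delta\phi_\eta/4\pi$. The bumps have disjoint supports, hence
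$$\cD(\eta)=d_0L^3+(d_1-d_0-\mu)|\eta|+\gamma_0w_0+\gamma_1w_1.$$
Summing $\eta_k+\eta_l-1$ over all edges gives $|\eta|=L^3/2+(w_1-w_0)/6$. The proposition follows with $J=\frac12\min(\gamma_0,\gamma_1)$, for $|d_1-d_0-\mu|<6J$.\qed

\subsection{Measuring the field: proof of Proposition \ref{explore}}
\paragraph*{Step 1. Testing one site.}
Fix $k\in\Lambda$. Let $\omega$ be the square of a Lipschitz function, with $\1_{[-1,1]^3}\leq\omega\leq\1_{[-2,2]^3}$. For the integers $m\geq0$ with $2^{m+3}\leq L$, put
$$\omega_m=\omega(2^{-m}(\cdot-k)),\qquad n_m(X)=8^{-m}\int\omega_m\,g*\hr.$$
For $m\geq-1$, let $B_{k,m}$ be the set of sites within a distance $2^{m+1}$ of $k$, and let $Q_{k,m}$ be the union of their cells. By \eqref{gauss},
$$8^mn_m=\int\omega_m\,g*\rho_\eta-\int\nabla\omega_m\cdot E\leq C_18^m+C2^{m/2}\|E\|_{L^2(Q_{k,m})}.$$
With $n_*=C_1+1$, we deduce that
\begin{equation}\label{crowded}
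n_m\geq n_*\quad\Longrightarrow\quad\int_{Q_{k,m}}|E|^2\geq c\,32^m\geq c|B_{k,m}|.
\end{equation}
On the other hand, since $h^3N\leq L^3$, a dyadic decomposition gives
\begin{equation}\label{sparse}
n_m\leq2n_*\ \text{ for all }m\quad\Longrightarrow\quad\int(1+|x-k|)^{-6}d\hr\leq C.
\end{equation}

Let $\kappa$ be the continuous function which is $0$ on $(-\infty,1]$, $\pi/2$ on $[2,\infty)$, and affine in between. Put
$$\alpha_m=\kappa(n_m/n_*),\qquad\alpha=\kappa(\|E\|_{L^2(Q_k)}/E_*),\qquad\Pi=\prod_m\cos\alpha_m,$$
$$F_m=\sin\alpha_m\prod_{0\leq m'<m}\cos\alpha_{m'},\qquad F_{-1}=\Pi\sin\alpha,\qquad F_{\rm good}=\Pi\cos\alpha.$$
The squares of the functions $F$ add up to 1, and the squares of their gradients in $X$ add up to at most $\sum_m|\nabla\alpha_m|^2+\Pi^2|\nabla\alpha|^2$.

Since $|\nabla\omega_m|^2\leq C4^{-m}\omega_m$, we have $|\nabla n_m|^2\leq Ch^332^{-m}n_m$. Hence $|\nabla\alpha_m|^2\leq Ch^332^{-m}$. Where $\Pi\neq0$, \eqref{gauss} and \eqref{sparse} give $|\nabla\alpha|^2\leq C_rE_*^{-2}h^3$. We now apply Lemma \ref{measure} with the weights $\pi_{\rm good}=1/2$ and $\pi_m=2^{-m-3}$. For any state $\Gamma$, it gives an outcome for which the normalized state $\Gamma'\propto F\Gamma F$ satisfies
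\begin{equation}\label{cost}
\cF_\eta[\Gamma']\leq\cF_\eta[\Gamma]+C_rE_*^{-2}h^8+T(m+3)\log2,
\end{equation}
where $m$ is read as $-2$ for the good outcome.

To \emph{test} $k$ means to replace $\Gamma$ by such a $\Gamma'$. We have no control on which outcome is obtained. If it is good, the bounds in \textbf{(B2)} hold at $k$ almost surely. If it is $m\geq-1$, then by \eqref{crowded} and the definition of $\alpha$,
\begin{equation}\label{bad}
\int_{Q_{k,m}}|E|^2\geq cE_*^2|B_{k,m}|\quad\text{almost surely.}
\end{equation}
Later tests only multiply by functions of $X$. They preserve these almost sure properties.

\paragraph*{Step 2. The exploration.}
Start with a minimizer of $\cF_\eta[\cdot]$, and with $B$ equal to the set of the ends of the walls of $W$. Repeat the following two operations as long as one of them changes something.
\begin{itemize}
\item If a wall has an end in $\{d\leq2\ell\}$, add both its ends to $B$.
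\item If a site $k$ with $0<d(k)\leq\ell$ has not been tested, test it. If the outcome is $m\geq-1$, add $B_{k,m}$ to $B$.
\end{itemize}
The procedure stops because $\Lambda$ is finite. Let $\Gamma_*$ be the final state. Properties \textbf{(B1)} and \textbf{(B2)} hold by construction.

The set $B$ consists of at most $2w_B$ ends of walls, and of cubes satisfying \eqref{bad}. By the Vitali covering lemma, some disjoint subfamily of these cubes contains at least $1/27$ of the sites of their union. This gives \textbf{(B3)}.

At most $C\ell^3|B|$ sites were tested. A site is outside the current set $B$ when it is tested, so that two sites with the same outcome $m\geq0$ are more than $2^{m+1}$ apart. There are thus at most $8^{-m}|B|$ of them. Summing \eqref{cost} over all tests gives \textbf{(B4)}.\qed

\subsection{Cutting and screening: proof of Proposition \ref{surgery}}
The constants $C$ below do not depend on $E_*$, $\ell$ or $r$. We shall choose $E_*$ in Step 3, and then $\delta$, $\ell$, $r$ and $(h,\vartheta)$ in this order.

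\paragraph*{Step 1. The new nuclei.}
By \textbf{(B1)}, the walls with both ends in $B$ form a union of contours which includes the winding ones. They are the cut of a function $\tau:\Lambda\to\{\pm1\}$, which we normalize by $\tau_0=1$ and extend to be constant on cells. If $\tau(x)\neq\tau(y)$, then $|x-y|_\infty\geq d(x)+d(y)$. On $\{d>2\}$ we may therefore define an injective local translation by
$$Ux=x\ \text{ if }\tau(x)=1,\qquad Ux=x+(1,0,0)\ \text{ if }\tau(x)=-1.$$
We also write $U$ for its action on functions, measures and states.

Put $\eta'_{Uk}=\eta_k$ when $d(k)>5$. The remaining sites satisfy $d\leq6$, and there we define $\eta'$ by $\sigma'=\tau\sigma$. A unit translation reverses the order parameter, so that $\sigma'_{Uk}=\tau_k\sigma_k$. Also, $\tau\sigma$ is constant along every edge with an end in $\{d\leq2\ell\}$. It follows that $\sigma'=\tau\sigma$ on $\{d\leq2\ell-2\}$, and that the walls of $\eta'$ are the images of the walls of $\eta$ outside $B$, with the same types. By Proposition \ref{ising},
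\begin{equation}\label{gain}
\cD(\eta')\leq\cD(\eta)-Jw_B,\qquad\phi_{\eta'}\circ U=\phi_\eta,\quad\rho_{\eta'}\circ U=\rho_\eta\ \text{ on }\{d>10\}.
\end{equation}
The set $B$ and the restriction of $\eta$ to $\{d\leq5\}$ determine $U$. Together with $\eta'$ they determine $\eta$. It remains to prove \eqref{peierls}.

\paragraph*{Step 2. The position of the cut.}
Let $\mathcal G_n=w_B+\big\langle\int_{\{d\leq n\}}|E|^2\big\rangle$, with the expectation taken in $\Gamma_*$. By \textbf{(B2)} and \textbf{(B3)},
$$cE_*^2|B|\leq\mathcal G_0\leq\mathcal G_\ell\leq\mathcal G_0+C\ell^3|B|.$$
Thus $\mathcal G_n$ cannot grow exponentially on $[0,\ell]$. Given $\delta>0$, if $\ell$ is large enough in terms of $\delta$ and $E_*$, there is an integer $0\leq n\leq\ell-40$ such that
\begin{equation}\label{layer}
\cE:=\mathcal G_{n+40}-\mathcal G_n\leq\delta\,\mathcal G_n.
\end{equation}
For $t\in[n+20,n+21]\cap r\Z$ and $r\leq s\leq10^{-2}$, consider the strip $\Sigma_s=\{|d-t|\leq10s\}$. By averaging over $t$, we can fix $t$ so that
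\begin{equation}\label{strip}
\av{\int_{\Sigma_r}|E|^2}\leq Cr\,\cE.
\end{equation}

Let $\theta_s=\sin\kappa(1+(d-t)/s)$. It vanishes for $d\leq t$ and equals 1 for $d\geq t+s$. We cut $\Gamma_*$ with $\theta=\theta_r$, as described in the Appendix. Each electron is now labelled as \emph{kept} or \emph{discarded}. The $N_K$ kept electrons $X_K$, with density $\hr_K$, are in $\{d\geq t\}$. The $N_D$ discarded ones are in $\{d\leq t+r\}$. By \textbf{(B2)}, the kinetic energy increases by at most $C_rh^2\ell^3|B|$.

\paragraph*{Step 3. The charge left on the cut.}
Define
$$R_s=g*\big(\hr_K-\1_{\{d>t-5r\}}\rho_\eta\big)-\dv(\theta_sE),\qquad R=R_r.$$
By \eqref{gauss}, $R_s$ vanishes where $|d-t|>6s$. Let $(\chi_j)_{j\in\Lambda}$ be the translates of a smooth function $\chi_0\geq0$, such that $\sum_j\chi_j=1$ and $\chi_j$ is supported in $\tilde Q_j=j+[-1,1]^3$. Let $I$ be the set of the $j$ for which $\tilde Q_j$ meets $\Sigma_r$. Then $|I|\leq C\ell^3|B|$.

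\begin{lemma}\label{residual}
For $j\in I$ and $f\in H^1(\tilde Q_j)$,
$$\int\chi_j|f|\,|R_s|\leq C\Big(s^{-1/2}\|E\|_{L^2(\Sigma_s\cap\tilde Q_j)}+s^{1/6}\Big)\|f\|_{H^1(\tilde Q_j)}.$$
\end{lemma}
\begin{proof}
The set $\Sigma_s\cap\tilde Q_j$ is covered by a bounded number of coordinate slabs of width $20s$. Its volume is thus at most $Cs$, and
$$\|f\|_{L^2(\Sigma_s\cap\tilde Q_j)}\leq Cs^{1/2}\|f\|_{H^1}.$$
There is no wall near $\tilde Q_j$, so that $\rho_\eta\geq0$ there, with a bounded $L^{3/2}$ norm.

Let $0\leq\psi\leq1$ be equal to 1 where $|d-t|\leq6s$ and to 0 outside $\Sigma_s$, with $|\nabla\psi|\leq1/s$. Both $g*\hr_K$ and $\theta_s\,g*\hr$ lie between $0$ and $g*\hr$, and similarly for the terms containing $\rho_\eta$. Therefore, on $\tilde Q_j$,
$$|R_s|\leq\psi\,(g*\hr+g*\rho_\eta)+|\nabla\theta_s||E|=\psi\,(\dv E+2g*\rho_\eta)+|\nabla\theta_s||E|.$$
Multiply by $\chi_j|f|$ and integrate the divergence by parts. The terms containing $E$ are bounded by
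$$C\|E\|_{L^2(\Sigma_s\cap\tilde Q_j)}\big(s^{-1}\|f\|_{L^2(\Sigma_s\cap\tilde Q_j)}+\|f\|_{H^1}\big).$$
The other term is at most $Cs^{1/6}\|f\|_{L^6}$ by H\"older's inequality. We conclude with the Sobolev inequality.
\end{proof}

The charge to be screened near $j$ is
$$\Phi_j=\int\chi_jR=\int\chi_j\,g*\big(\hr_K-\1_{\{d>t-5r\}}\rho_\eta\big)+\int\theta\,\nabla\chi_j\cdot E.$$
Put $A_j=r^{-1/2}\|E\|_{L^2(\Sigma_r\cap\tilde Q_j)}+r^{1/6}$. Lemma \ref{residual} with $s=r$, and \eqref{strip}, give
\begin{equation}\label{Aj}
|\Phi_j|\leq CA_j,\qquad\sum_{j\in I}\av{A_j^2}\leq C\cE+\eps|B|.
\end{equation}
We also need a uniform bound. We have $\Phi_j=\int\chi_jR_s+\int(\theta-\theta_s)\nabla\chi_j\cdot E$. By Lemma \ref{residual} and \textbf{(B2)}, it follows that $|\Phi_j|\leq C(s^{-1/2}E_*+s^{1/6})$ almost surely. We fix first $s$ and then $E_*$ so small that, for all $r\leq s$,
\begin{equation}\label{capacity}
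|\Phi_j|\leq10^{-4}\rho_0\quad\text{almost surely.}
\end{equation}
Finally we note that
\begin{equation}\label{total}
\sum_{j\in I}\Phi_j=h^3N_K-\int_{\{d>t-5r\}}\rho_\eta .
\end{equation}

\paragraph*{Step 4. Measuring this charge.}
Let $\beta$ be the convolution of $(1-|x|)_+$ with an even smooth probability density supported in $[-1,1]$. Then $\sqrt\beta$ is Lipschitz, and for all real $x$
$$\sum_{i\in\Z}\beta(i-x)=1,\qquad\sum_{i\in\Z}(i-x)\beta(i-x)=0.$$
We apply Lemma \ref{measure} to the cut state. The outcomes are the pairs $\alpha=(y,N')$ with $y\in(r\Z)^I$, and
$$F_\alpha=\1(N_K=N')\prod_{j\in I}\sqrt{\beta\big((y_j-\Phi_j)/r\big)}.$$
Given the labelled positions, the errors $\xi_j=y_j-\Phi_j$ are independent, centred, and bounded by $2r$. The errors must not be biased, since a bias would have a long-range energy. This time we therefore average over the outcomes instead of selecting one. From now on $\av{\cdot}$ includes this average. The law of $X$ is still that of $\Gamma_*$.

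By \eqref{gauss} and \textbf{(B2)}, $|\nabla\Phi_j|^2\leq C_rh^3$ almost surely. The kinetic cost is thus at most $C_rh^8|I|$. By \eqref{capacity} and \eqref{total}, at most $(C/(rh^3))^{2|I|}$ outcomes have a probability $p_\alpha>0$. We take uniform weights on them, and note that $T\log(1/h)\to0$. Let $\Gamma_\alpha^K$ and $\Gamma_\alpha^D$ be the reduced states of the kept and of the discarded electrons, for the outcome $\alpha$. Subadditivity of the entropy gives
\begin{equation}\label{entropy}
TS(\Gamma_*)\leq T\sum_\alpha p_\alpha\big(S(\Gamma^K_\alpha)+S(\Gamma^D_\alpha)\big)+\eps|B|.
\end{equation}

\paragraph*{Step 5. The new electrons.}
The hole to be filled is $\Omega=\T\setminus U\{d>t-5r\}$. It satisfies $\{d\leq t-2\}\subset\Omega\subset\{d\leq t+1\}$. On $\Omega$ we have $\rho_{\eta'}=P'(\phi_{\eta'})\geq\rho_0$. For $j\in I$, let $j^*$ be a site with $|j^*-j|_\infty\leq5$ and $d(j^*)=d(j)-5$. Then $Q_{j^*}\subset\Omega$, and each site is used at most $11^3$ times. Let $\bar\xi$ be the arithmetic mean of the $\xi_j$, and put
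$$q_j=-y_j+\bar\xi=-\Phi_j-(\xi_j-\bar\xi),\qquad\tilde\rho=\1_\Omega\,\rho_{\eta'}+\sum_{j\in I}q_j\1_{Q_{j^*}}.$$
By \eqref{total}, $\bar\xi$ and hence $\tilde\rho$ depend only on the outcome $\alpha$. By \eqref{capacity}, $|\tilde\rho-\rho_{\eta'}|\leq\rho_0/2$ on $\Omega$ if $r$ is small. By \eqref{gain} and \eqref{total},
$$\int\tilde\rho=\int\rho_{\eta'}-h^3N_K.$$
This is exactly the electronic charge missing for neutrality, and it is an integer multiple of $h^3$.

Let $\Gamma'_\alpha$ be the antisymmetrized product of $U\Gamma^K_\alpha$ with the state given by Lemma \ref{trial} for $\tilde\rho$. The two factors are supported at a distance at least $4r$ from each other. Thus $\Gamma'_\alpha$ is a trial state for $\cF(\eta')$, there is no exchange term between the factors, and $S(\Gamma'_\alpha)\geq S(\Gamma^K_\alpha)$.

The second derivative of $P^*$ is bounded on $[\rho_0/2,\infty)$. Also $g*\phi_{\eta'}\to\phi_{\eta'}$ in $L^{5/2}$ as $r\to0$, uniformly over the cells. Hence
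\begin{equation}\label{fresh}
\int_\Omega\big(P^*(\tilde\rho)+P(\phi_{\eta'})\big)-\int\phi_{\eta'}\,g*\tilde\rho\leq C\sum_{j\in I}q_j^2+\eps|B|.
\end{equation}
By \eqref{Aj}, the expectation of the right side is at most $C\cE+\eps|B|$.

We collect in one quantity the terms which will cancel:
\begin{multline*}
\Xi=\int_{\{d>t\}}P(\phi_\eta)+\av{\cY(UX_K,\rho_{\eta'}-g*\tilde\rho)}\\
+\sum_\alpha p_\alpha\Big(\Big\langle\cK-\int\phi_\eta\,d\hr\Big\rangle_{\Gamma^K_\alpha}-TS(\Gamma^K_\alpha)\Big).
\end{multline*}
Note that $\int_{\Sigma_r}P(\phi_\eta)\leq\eps|B|$, because $|x|^{-5/2}$ is locally integrable. We use \eqref{decomp} for $\eta'$. By Lemma \ref{trial}, averaging the term $\cC$ over the new electrons gives at most $\cC(UX_K,\rho_{\eta'}-g*\tilde\rho)+\eps|B|$. With \eqref{smear}, \eqref{gain} and \eqref{fresh}, we obtain
\begin{equation}\label{upper}
\cF(\eta')\leq\sum_\alpha p_\alpha\cF_{\eta'}[\Gamma'_\alpha]\leq\cD(\eta')+\Xi+\av{D(\nu)}+C\cE+\eps|B|,
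\end{equation}
where $\nu=g*(U\hr_K+g*\tilde\rho-\rho_{\eta'})$.

\paragraph*{Step 6. The new field.}
Let $b_j=g*g*\1_{Q_{j^*}}$ and $\rho_\Omega=\1_\Omega\rho_{\eta'}$. By the definition of $R$, we have $\nu=\nu_0-\sum_j(\xi_j-\bar\xi)b_j$, where
$$\nu_0=\dv U(\theta E)+\sum_{j\in I}\big(U(\chi_jR)-\Phi_jb_j\big)+g*(g*\rho_\Omega-\rho_\Omega)$$
depends only on the labelled positions. Given these positions, the vector $(\xi_j-\bar\xi)_j$ is centred and its covariance matrix is at most $4r^2$. Since $D\geq0$ and $D(b_j)\leq C$, it follows that
\begin{equation}\label{noise}
\av{D(\nu)}\leq\av{D(\nu_0)}+Cr^2|I|.
\end{equation}

The charge $U(\chi_jR)-\Phi_jb_j$ has integral zero and is supported in the cube $j+[-6,6]^3$. By Lemma \ref{residual}, it is a linear form of norm at most $CA_j$ on the space $H^1$ of this cube. By Poincar\'e's inequality and the Riesz representation theorem, it is the divergence of a field $F_j$ supported in the cube, with $\|F_j\|_{L^2}\leq CA_j$.

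By Newton's theorem, $g-\delta_0=\dv\mathbf k$ with $|\mathbf k|\leq C|x|^{-2}\1(|x|\leq r)$. The last term of $\nu_0$ is thus the divergence of $F_\Omega=g*\mathbf k*\rho_\Omega$. We have $\|\mathbf k\|_{L^{6/5}}\leq Cr^{1/2}$, and $\rho_\Omega$ is bounded in $L^{3/2}$ on each cell. Young's inequality gives $\|F_\Omega\|_{L^2}^2\leq Cr\ell^3|B|$.

The field $F=F_\Omega+\sum_jF_j$ is supported in $\{d\leq t+8\}$. It therefore overlaps $U(\theta E)$ only in the image of $\{t\leq d\leq t+9\}$, a set which is contained in $\{n<d\leq n+40\}$. The supports of the $F_j$ have bounded overlap. Using \eqref{thomson} with the field $U(\theta E)+F$, then \eqref{Aj} and \eqref{noise}, we find
\begin{equation}\label{newfield}
\av{D(\nu)}\leq2\pi\av{\int_{\{d>t\}}|E|^2}+C\cE+\eps|B|.
\end{equation}

\paragraph*{Step 7. Comparison with the original state.}
The bounds of Proposition \ref{ising} imply that $Y*|\rho_\eta|$, $Y*|\rho_{\eta'}|$ and $Y*g*\tilde\rho$ are at most $Cr^{1/2}$. Since $Y$ has range $2r$, \eqref{gain} gives
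$$\big(Y*(\rho_{\eta'}-g*\tilde\rho)\big)\circ U=Y*\rho_\eta\quad\text{on }\{d\geq t\}.$$
The repulsion $Y\geq0$ involving discarded electrons can be dropped. If $h$ is so small that $\kappa_rh^3\leq r^{1/2}$, we obtain
$$\cY(X,\rho_\eta)\geq\cY(UX_K,\rho_{\eta'}-g*\tilde\rho)-C_2r^{1/2}h^3N_D-\eps|B|.$$
We apply Lemma \ref{lower} to each $\Gamma^D_\alpha$, with $V=\phi_\eta+C_2r^{1/2}$, on the union of grid cubes $\{d\leq t+r\}$. This gives
$$\Big\langle\cK-\int V\,d\hr\Big\rangle_{\Gamma^D_\alpha}-TS(\Gamma^D_\alpha)\geq-\int_{\{d\leq t\}}P(\phi_\eta)-\eps|B|.$$
Inserting these two bounds, \eqref{entropy}, and the kinetic costs of Steps 2 and 4 into \eqref{decomp} and \eqref{field}, we arrive at
\begin{equation}\label{lowerb}
\cF_\eta[\Gamma_*]\geq\cD(\eta)+\Xi+2\pi\av{\int_\T|E|^2}-\eps|B|.
\end{equation}

The quantity $\Xi$ cancels between \eqref{upper} and \eqref{lowerb}. With \eqref{gain}, \eqref{layer}, \eqref{newfield} and \textbf{(B4)}, we get
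\begin{align*}
\cF(\eta')&\leq\cF(\eta)-Jw_B-2\pi\av{\int_{\{d\leq t\}}|E|^2}+C\cE+\eps|B|\\
&\leq\cF(\eta)-\big(\min(J,2\pi)-C\delta\big)\mathcal G_n+\eps|B|.
\end{align*}
We choose $\delta=\min(J,2\pi)/(2C)$, which fixes $\ell$ in Step 2. Since $\mathcal G_n\geq cE_*^2|B|$, we obtain \eqref{peierls} by taking first $r$, and then $h$ and $\vartheta$, small enough.\qed

\appendix
\section{Measuring and cutting a many-electron state}
\subsection{Measurements}
\begin{lemma}\label{measure}
Let $(F_\alpha)$ be a finite family of real symmetric Lipschitz functions of the positions, with $\sum_\alpha F_\alpha^2=1$. Write $F_\alpha\Gamma F_\alpha=p_\alpha\Gamma_\alpha$ with $\tr\Gamma_\alpha=1$. The law of the positions is the same in $\sum_\alpha p_\alpha\Gamma_\alpha$ as in $\Gamma$, and
$$\sum_\alpha p_\alpha\av{\cK}_{\Gamma_\alpha}=\av{\cK}_\Gamma+\lambda^{-1}h^5\Big\langle\sum_\alpha|\nabla F_\alpha|^2\Big\rangle_\Gamma .$$
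Moreover, if $\pi_\alpha>0$ whenever $p_\alpha>0$, and $\sum_\alpha\pi_\alpha\leq1$, then
$$S(\Gamma)\leq\sum_\alpha p_\alpha\big(S(\Gamma_\alpha)-\log\pi_\alpha\big).$$
\end{lemma}
\begin{proof}
The first statement is clear, and the second is the IMS formula. The map $\Gamma\mapsto\sum_\alpha F_\alpha\Gamma F_\alpha$ preserves both the trace and the identity, hence it does not decrease the entropy. The entropy of a mixture is at most $\sum_\alpha p_\alpha(S(\Gamma_\alpha)-\log p_\alpha)$; see \cite{W} for these facts. Finally $\sum_\alpha p_\alpha\log(p_\alpha/\pi_\alpha)\geq0$.
\end{proof}

\subsection{Cuts}
Let $\theta,\theta'\geq0$ be Lipschitz functions on $\T$ with $\theta^2+\theta'^2=1$. Following the appendix of \cite[Part II]{HLS}, we second-quantize the isometry $f\mapsto\theta f\oplus\theta'f$. On $N$ electrons this is the isometry
$$\Psi\ \longmapsto\ \bigoplus_{N_K=0}^N\binom N{N_K}^{1/2}\prod_{i\leq N_K}\theta(x_i)\prod_{i>N_K}\theta'(x_i)\,\Psi$$
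into $\bigoplus_{N_K}\bigwedge^{N_K}L^2\otimes\bigwedge^{N-N_K}L^2$. The electrons in the first factor are the kept ones, and those in the second are the discarded ones.

Transporting a state by this isometry changes neither its entropy nor the law of the unlabelled positions. By the IMS formula, the total kinetic energy increases by
$$\lambda^{-1}h^2\av{\int\big(|\nabla\theta|^2+|\nabla\theta'|^2\big)\,d\hr}.$$
Lemma \ref{measure} holds on the new space with the same proof. The functions $F_\alpha$ may then depend on $N_K$, and need only be symmetric within each of the two groups. Once $N_K$ has been measured, the state lives on a tensor product, and its entropy is at most the sum of the entropies of its two partial traces.

\end{document}
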